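\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{Def}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\def\RR{\mathbb R}
\def\tr{\operatorname{tr}}
\def\sA{\mathsf A}
\def\sS{\mathsf S}
\def\cD{\mathcal D}
\def\cQ{\mathcal Q}
\def\cG{\mathcal G}
\def\bc{\mathbf c}

\begin{document}

\title{Sharp Schauder theory for viscosity solutions of the $\sigma_k$-Yamabe equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the H\"older regularity of the background metric that is needed for continuous viscosity solutions of the positive $\sigma_k$-Yamabe equation to be classical. For $k=2$, every $C^{2+\alpha}$ metric with $\alpha>0$ has this property. For $k\ge3$, it holds for all $C^{2+\alpha}$ metrics exactly when $\alpha>2(k-1)/(k+1)$. The prescribed curvature need only be positive and H\"older continuous. The proof uses a maximum principle on chords and, for $k=2$, a corrector built from the Gauss equation.
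\end{abstract}

\section{Introduction}

This paper gives the optimal interior regularity, in the H\"older scale, of conformal metrics with prescribed positive $\sigma_k$-curvature.

Let $(M,g)$ be a Riemannian manifold of dimension $n\ge3$, with Schouten tensor
\[
A_g=\frac1{n-2}\Big(\mathrm{Ric}_g-\frac{R_g}{2(n-1)}g\Big).
\]
Let $2\le k\le n$, let $\sigma_k$ be the $k$-th elementary symmetric function, and put $\Gamma_k=\{\sigma_1>0,\dots,\sigma_k>0\}$. Given $\psi>0$, we consider the equation
\begin{equation}\label{eq}
\sigma_k^{1/k}\big(\lambda(A_{w^{-2}g})\big)=\psi,\qquad \lambda(A_{w^{-2}g})\in\Gamma_k,\qquad w>0,
\end{equation}
where eigenvalues are taken with respect to $w^{-2}g$. For constant $\psi$ this is the $\sigma_k$-Yamabe equation of Viaclovsky \cite{V}. For its existence theory see \cite{CGY,CGW,GeW,GV,LL03,LL05,STW} and the references there.

For $0<\alpha<2$ we write $C^\alpha$ and $C^{2+\alpha}$ for the usual H\"older classes. When $\alpha=1$ these mean $C^{0,1}$ and $C^{2,1}$. For the classical Yamabe equation, Schauder theory applies as soon as $g\in C^{2+\alpha}$ for some $\alpha>0$. Our main result says what replaces this fact for \eqref{eq}. Set
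\[
\alpha_2=0,\qquad \alpha_k=\frac{2(k-1)}{k+1}\quad\text{for }k\ge3 .
\]
Viscosity solutions are defined in Definition \ref{visc}.

\begin{thm}[Interior regularity]\label{main}
Let $n\ge3$, $2\le k\le n$ and $\alpha_k<\alpha<2$. Suppose that $g\in C^{2+\alpha}_{loc}$ and $0<\psi\in C^\gamma_{loc}$, where $0<\gamma\le\alpha$ and $\gamma\ne1$. Then every continuous viscosity solution of \eqref{eq} belongs to $C^{2+\gamma}_{loc}$. It is smooth if $g$ and $\psi$ are smooth.
\end{thm}

For $k\ge 3$ the condition $\alpha>\alpha_k$ cannot be weakened, even for constant curvature.

\begin{thm}[Sharpness]\label{sharp}
Let $3\le k\le n$ and $\beta=\frac{k-1}{k+1}$. Near the origin of $\RR^{k-1}_y\times\RR^{n-k+1}_z$ there is a metric $g\in C^{2+\alpha_k}$ for which $w=1+|y|^{1+\beta}$ is a viscosity solution of \eqref{eq} with $\psi\equiv1$. The Ricci curvature of $w^{-2}g$ is unbounded.
\end{thm}

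Viscosity solutions of conformally invariant equations were studied by Li \cite{Li}. Li, Nguyen and Wang \cite{LNW} proved that continuous viscosity solutions of the degenerate equation on Euclidean domains are locally Lipschitz, and their paper is our starting point. The local second derivative estimates of Guan and Wang \cite{GW}, Li and Li \cite{LL03} and Chen \cite{Chen} differentiate the equation twice. They therefore use four derivatives of $g$ and two of $\psi$. Duncan and Nguyen \cite{DN} treated $W^{2,p}$ strong solutions on Euclidean domains; see also \cite{D}. In the negative cone there is no analogue of Theorem \ref{main}, even for flat $g$ \cite{LN}.

Schauder estimates with H\"older right hand side are known for Monge--Amp\`ere type equations of optimal transport \cite{LTW}. They have recently been developed for Hessian equations on Euclidean domains; see \cite{CZZ,HLT,JLZ,Lyu}. A rough metric causes a different difficulty, because the rough term $A_g$ then lies inside an operator which is not uniformly elliptic.

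\begin{Def}\label{visc}
A positive continuous function $w$ is a viscosity subsolution of \eqref{eq} if, whenever $\varphi\in C^2$ touches $w$ from above, $\lambda=\lambda(A_{\varphi^{-2}g})$ satisfies $\lambda\in\Gamma_k$ and $\sigma_k^{1/k}(\lambda)\ge\psi$ at the contact point. It is a viscosity supersolution if, whenever $\varphi$ touches from below, either $\lambda\notin\Gamma_k$ or $\sigma_k^{1/k}(\lambda)\le\psi$ there. It is a viscosity solution if it is both.
\end{Def}

Theorem \ref{main} rests on the following estimate.

\begin{thm}[Local estimate]\label{apriori}
Let $\alpha_k<\alpha<2$, $0<\gamma\le\alpha$ and $\gamma<1$. Let $g$ be a metric on $\bar B_1\subset\RR^n$ and let $w\in C^2(\bar B_1)$ solve \eqref{eq}. If $g\ge C_0^{-1}I$ and
\[
\|g\|_{C^{2+\alpha}}+\|\log\psi\|_{C^\gamma}+\|\log w\|_{L^\infty}\le C_0,
\]
then $\|w\|_{C^{2+\gamma}(B_{1/2})}\le C(n,k,\alpha,\gamma,C_0)$.
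\end{thm}

We prove it by comparing the equation at three collinear points. Maximum principles of this kind go back to Korevaar \cite{Ko} and Ishii and Lions \cite{IL}. Hung, Liu and Trudinger \cite{HLT} recently used a three-point maximum principle for the quadratic Hessian and Monge--Amp\`ere equations with Dini right hand sides.

The threshold arises as follows. Suppose that $D^2w$ has size $H$ at scale $s$. The Schouten tensor contributes an error $s^\alpha$, which $\sigma_k$ may amplify by $H^{k-1}$. The gradient term of the equation contributes a gain $(Hs)^2$. The error is thus harmful only if $s^{-\alpha/(k-1)}\lesssim H\lesssim s^{\alpha/2-1}$, and this range is empty when $\alpha>2(k-1)/(k+1)$.

For $k=2$ this argument requires $\alpha>2/3$. To reach every $\alpha>0$, we use the fact that the linearization of $\sigma_2$ can degenerate only to the trace over a hyperplane. By the Gauss equation, that trace of $A_g$ contains, to leading order, only derivatives of $g$ tangent to the hyperplane. It can therefore be removed by a corrector. The hyperplane is not known in advance, and we select it by a min--max.

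Section \ref{s2} fixes notation. Section \ref{s3} proves Theorems \ref{apriori} and \ref{sharp}. Section \ref{s4} solves an auxiliary Dirichlet problem, and Section \ref{s5} proves Theorem \ref{main}.

\section{Preliminaries}\label{s2}

We regard $\Gamma_k$ as a cone of symmetric matrices and put $f=\sigma_k^{1/k}$. We write $M(\xi)=\xi^TM\xi$ and $M\cdot M'=\tr(MM')$. The following facts are standard \cite{CNS,W}.
\begin{enumerate}[(i)]
\item $\Gamma_k$ is convex. On it $f$ is concave and increasing, with $\tr Df\ge1$.
\item If $M\in\Gamma_k$, then $M$ has at least $k$ positive eigenvalues, and $\tr (M^2)\le(\tr M)^2$.
\item If $M\in\Gamma_k$, then $D\sigma_k(M)\ge c(n,k)\,\sigma_k(M)|M|^{-1}I$.
\end{enumerate}
For $0\le\tau\le1$ define
\[
\Gamma^\tau=\{M:M+\tau(\tr M)I\in\Gamma_k\},\qquad f_\tau(M)=f(M+\tau(\tr M)I).
\]
Matrices in $\Gamma^\tau$ have positive trace.

In local coordinates let $E=g^{-1/2}$ and $\sS=EA_gE$. Let $\mathsf C^l=E(\Gamma_{ij}^l)E$, where $\Gamma_{ij}^l$ are the Christoffel symbols. With $D$ denoting coordinate derivatives, put
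\begin{equation}\label{defA}
\sA[w]=ED^2wE-\frac{|EDw|^2}{2w}I+w\sS-\mathsf C^l\partial_lw .
\end{equation}
Equation \eqref{eq} is the case $\tau=0$ of
\begin{equation}\label{eqt}
f_\tau(\sA[w])=\psi/w,\qquad \sA[w]\in\Gamma^\tau .
\end{equation}

A \emph{chord} is a triple $\bc=(x_1,x_2,t)\in\RR^n\times\RR^n\times[0,1]$. We attach to it
\begin{gather*}
t_1=t,\quad t_2=1-t,\quad x_0=t_1x_1+t_2x_2,\quad r=|x_1-x_2|,\quad u=\frac{x_1-x_2}r,\\
V=t_1t_2r^2=\sum t_i|x_i-x_0|^2,\qquad \cD\phi=\sum t_i\phi(x_i)-\phi(x_0).
\end{gather*}
Sums run over $i=1,2$. A subscript $0$, $1$ or $2$ on a function indicates its value at the corresponding point. By Taylor's formula and Jensen's inequality,
\begin{equation}\label{Dest}
|\cD\phi|\le\tfrac12V\sup|D^2\phi|,\qquad|\cD\phi|\le\frac{2V}r\sup|D\phi|,\qquad|\cD\phi|\le[\phi]_\alpha V^{\alpha/2}.
\end{equation}
Here $[\phi]_\alpha$ is the top order seminorm of $C^\alpha$. We also have
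\begin{equation}\label{prod}
\cD[\phi\phi']=\phi_0\cD\phi'+\phi'_0\cD\phi+\sum t_i(\phi_i-\phi_0)(\phi'_i-\phi'_0).
\end{equation}
The derivative of $\cD\phi$ along a variation $\dot\bc=(\xi_1,\xi_2,\dot t)$ is
\begin{equation}\label{Ddot}
(\cD\phi)^{\boldsymbol\cdot}=\sum t_i(D\phi_i-D\phi_0)\cdot\xi_i+\dot t\,(\phi_1-\phi_2-rD\phi_0\cdot u).
\end{equation}

\section{The second derivative estimate}\label{s3}

We prove the following extension of Theorem \ref{apriori}.

\begin{thm}\label{apt}
Theorem \ref{apriori} holds for solutions of \eqref{eqt}, with a constant independent of $\tau\in[0,1]$.
\end{thm}

When $k=2$ we may replace $\alpha$ by $\gamma$, so in that case we assume $\alpha<1$.

\subsection{A H\"older estimate and a rescaling}

The first lemma combines the method of \cite{IL} with a change of unknown similar to that in \cite[Section 3.2]{LNW}.

\begin{lem}\label{holder}
Under the hypotheses of Theorem \ref{apt}, $\|w\|_{C^{2/3}(B_{3/4})}\le C$.
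\end{lem}

\begin{proof}
Write $\log w=\varphi(v)$, where $\varphi(0)=-C_0$ and $\varphi'(v)=2-e^{-3v}$. Then $0\le v\le2C_0$. On this interval $\varphi''\ge c>0$, and $a=\varphi''/\varphi'+\varphi'$ is decreasing. The matrix
\[
\mathsf M=\frac{\sA[w]}{w\varphi'(v)}=E\big(\nabla_g^2v+a(v)\,dv\otimes dv\big)E-\tfrac12\varphi'(v)|EDv|^2I+\frac{\sS}{\varphi'(v)}
\]
lies in $\Gamma^\tau$ and satisfies $f_\tau(\mathsf M)\le C$.

Let $z=(1-|x|^2)(1-|y|^2)$, and let $L$ be the maximum of $z\,(v(x)-v(y))|x-y|^{-2/3}$. Suppose that $L$ is large. It is attained at distinct interior points $x,y$. Put $\delta=v(x)-v(y)$ and $p=\delta/|x-y|$. Then
\[
z^{-1}\le Cp/L,\qquad \delta p^2=L^3z^{-3}\ge L^3 .
\]
The function $v(x)-v(y)-L|x-y|^{2/3}/z$ has a maximum at this pair. Hence $|Dv(x)-Dv(y)|\le C\delta/z$, and both gradients have length comparable to $p$. Second variations in the directions $(E(x)\eta,E(y)\eta)$ give
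\[
(ED^2vE)(x)-(ED^2vE)(y)\le C\delta z^{-2}I .
\]
By the monotonicity of $a$ and $\varphi'$,
\[
\mathsf M(y)-\mathsf M(x)\ge\big[c\delta p^2-C(\delta z^{-2}+\delta pz^{-1}+1)\big]I\ge cL^3I .
\]
Thus $f_\tau(\mathsf M(y))\ge cL^3$, which bounds $L$.
\end{proof}

The main step is the bound
\begin{equation}\label{goal}
(\tfrac34-|x|)^2|D^2w|\le C\quad\text{in }B_{3/4}.
\end{equation}
Suppose that it fails along a sequence of data $(g,\psi,\tau,w)$. We omit the index, and $o(1)$ refers to this sequence. Let $\bar x$ maximize the left side of \eqref{goal}, and put $d=\frac34-|\bar x|$ and $\rho=|D^2w(\bar x)|^{-1/2}$. Then $\rho/d\to0$, and $|D^2w|\le4\rho^{-2}$ in $B_{d/2}(\bar x)$. Interpolating with Lemma \ref{holder} at scale $\rho^{3/2}$ gives $|Dw|\le C\rho^{-1/2}$ in $B_{d/4}(\bar x)$.

Make a quadratic change of coordinates so that $\bar x=0$, $g(0)=I$ and $Dg(0)=0$. Then replace $g(x)$ by $g(\rho x)$ and $w(x)$ by $w(\rho x)/w(0)$. On any fixed ball $B_{K+2}$ we eventually have
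\begin{gather}
f_\tau(\sA[w])=\rho^2\psi/w,\qquad\|\log\psi\|_{C^\gamma}\le C,\label{req}\\
|D^2w|\le C_1,\qquad|w-1|+|Dw|\le C\rho^{1/2},\qquad\lambda_{\max}(D^2w(0))\ge8c_0,\label{rw}\\
\|g-I\|_{C^2}\le C\rho^2,\qquad[D^2g]_\alpha+[\sS]_\alpha+[D\mathsf C]_\alpha\le C\rho^{2+\alpha},\label{rg}
\end{gather}
with a rescaled $\psi$. If $\alpha>1$, then also $|D^3g|\le C\rho^3$. The last inequality in \eqref{rw} holds because $|D^2w(0)|\ge c$, $D^2w=\sA[w]+o(1)$ and $\tr\sA[w]>0$.

The positive constants $C_1$ and $c_0$ do not depend on $K$. We fix $K$ so that
\begin{equation}\label{K}
2C_1K^{-2}\le c_0^2/16 .
\end{equation}
Other constants may depend on $K$.

\subsection{A corrector for $k=2$}

For a unit vector $e$ let $P=I-e\otimes e$.

\begin{lem}\label{corr}
Let $0<\alpha<1$ and $b=\rho^{2+3\alpha/4}$. There is a function $\chi(x,e)$ on $\bar B_{K+1}\times S^{n-1}$, even in $e$, with continuous derivatives $D_x^iD_e^j\chi$ for $i,j\le2$, such that
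\begin{equation}\label{chi}
|D_x^2D_e^j\chi|\le Cb\rho^{-j},\qquad|D_x^2D_e\chi\,(\eta,\cdot)|\le Cb|\eta|\quad\text{for }\eta\perp e .
\end{equation}
Moreover, for every chord in $\bar B_{K+1}$ and every fixed $e$,
\begin{equation}\label{trace}
\big|P\cdot\cD[\sS-ED_x^2\chi E]\big|\le C(\rho^2b+\rho^4r^\alpha).
\end{equation}
\end{lem}

\begin{proof}
The trace of $A_g$ over a hyperplane with unit normal $\nu$ is $\frac{1}{2(n-2)}(R_g-2\mathrm{Ric}_g(\nu,\nu))$. This involves only the sectional curvatures of planes in that hyperplane. Linearizing at $g=I$, we obtain
\[
P\cdot\sS=\mathcal L_eg+R_e,\qquad\mathcal L_eh=\frac{P^{ia}P^{jl}-P^{ij}P^{al}}{2(n-2)}\,\partial_{ij}h_{al}.
\]
The remainder $R_e$ consists of terms of the types $(g-I)*D^2g$ and $Dg*Dg$, with coefficients smooth in $g$. Hence $\|R_e\|_{C^\alpha}\le C\rho^4$.

Subtract from $g$ its second order Taylor polynomial at $0$, and multiply by a cutoff supported in $B_{K+2}$ and equal to $1$ on $B_{K+1}$. The result $h$ satisfies $\|h\|_{C^{2+\alpha}}\le C\rho^{2+\alpha}$, and $\mathcal L_eg-\mathcal L_eh$ is constant on $B_{K+1}$. Put $L_e=P+\rho\,e\otimes e$ and $\xi'=L_e\xi$, so that $P\xi'=P\xi$. Define $\chi$ by its Fourier transform:
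\[
\hat\chi(\xi,e)=\frac{P\xi'\otimes P\xi'-|P\xi'|^2P}{2(n-2)|\xi'|^2}\cdot\hat h(\xi)=:M(\xi',e)\cdot\hat h(\xi).
\]
Then
\begin{equation}\label{chieq}
(P+\rho^2e\otimes e)\cdot D_x^2\chi=\mathcal L_eh .
\end{equation}

Call a multiplier \emph{bounded} if, as a function of $\xi'$, it is homogeneous of degree zero with derivatives on the unit sphere bounded independently of $\rho$ and $e$. Such a multiplier acts by
\[
\phi\mapsto c'\phi(x)+\mathrm{p.v.}\!\int\mathcal K(z)\phi(x-L_ez)\,dz,
\]
where $|c'|\le C$, $|\mathcal K(z)|\le C|z|^{-n}$, and $\mathcal K$ has mean zero on spheres. If $\phi$ is supported in $B_{K+2}$ and $|x|\le K+1$, the integrand vanishes for $|z|>C/\rho$. The result is therefore at most $C|\log\rho|\,\|\phi\|_{C^\alpha}$ in absolute value.

Let $\mathsf m(\xi,e)=M(L_e\xi,e)$. The derivatives of $L_e$ in $e$ are bounded and $|L_e^{-1}|=\rho^{-1}$, so $\rho^jD_e^j\mathsf m$ is a bounded multiplier for each $j$. If $\eta\perp e$, then $\eta\cdot\xi=\eta\cdot\xi'$, and so
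\[
(\eta\cdot\xi)D_e\mathsf m=(\eta\cdot\xi')\,D_{\xi'}M\,(D_eL_e)\xi+(\eta\cdot\xi)D_eM .
\]
For $|\eta|=1$ this is a sum of terms $\xi_l$ times a bounded multiplier. Applying the preceding estimate to $\phi=D^2h$ gives \eqref{chi} and the asserted continuity. Finally, \eqref{trace} follows from \eqref{chieq}, \eqref{chi}, the bound on $R_e$, and $E=I+O(\rho^2)$.
\end{proof}

\subsection{Second variation along chords}\label{s33}

Fix $0<\sigma<\min(\gamma/2,\alpha/4)$ so small that
\begin{equation}\label{sigma}
\sigma\le\frac{\alpha^2}{80}\ \text{ if }k=2,\qquad
\frac{4+2\alpha}{2-\alpha}\Big(\frac\alpha2-\sigma\Big)>2k-2-\alpha\ \text{ if }k\ge3 .
\end{equation}
For $\sigma=0$ the second inequality is equivalent to $\alpha>\alpha_k$, so this choice is possible. Put
\[
\Omega(s)=s-\tfrac14s^{1+\sigma},\qquad\zeta(x)=\mu+C_1K^{-2}|x|^2 .
\]
On $[0,1]$ we have $\frac34s\le\Omega\le s$ and $\frac12\le\Omega'\le1$. We treat two cases at once:
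\begin{enumerate}[(I)]
\item $\mu=2c_0$, $\chi=0$ and $b=0$;
\item $k=2$, $\mu=c_0$, and $\chi,b$ are as in Lemma \ref{corr}.
\end{enumerate}
For chords with $|x_0|\le K$ and $r\le1$, set $V_e=t_1t_2((x_1-x_2)\cdot e)^2$ and
\[
\Phi(\bc,e)=\cD w+w(x_0)\,\cD[\chi(\cdot,e)]-\zeta(x_0)\Omega(V_e),\qquad\Phi^*(\bc)=\min_{|e|=1}\Phi(\bc,e).
\]
In this subsection we assume that $\Phi^*$ has a positive maximum at $\bc$, and we write $\epsilon=V^\sigma$. In case (II) we also assume that
\begin{equation}\label{H}
\epsilon\ge c\rho^{\alpha/10}.
\end{equation}
These assumptions are verified in Section \ref{s34}.

\medskip\noindent\emph{Step 1: location of the maximum.}
Since $\Phi^*(\bc)>0$, we have $V>0$ and $\Phi(\bc,u)>0$. By \eqref{Dest}, \eqref{rw} and \eqref{chi},
\begin{equation}\label{rsmall}
|x_0|<K,\qquad r\le C\rho^{1/2}.
\end{equation}
So the maximum is interior.

Let $e$ minimize $\Phi(\bc,\cdot)$, with $u\cdot e\ge0$. We have $|D_e^j\cD\chi|\le Cb\rho^{-j}V=o(V)$ for $j\le2$. Hence $e=u+o(1)$, and $\Phi_{ee}\ge cV$ in a fixed neighbourhood of $u$ on the sphere. The condition
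\begin{equation}\label{Phie}
0=\Phi_e=w(x_0)\cD[D_e\chi]-2\zeta(x_0)\Omega'(V_e)V(u\cdot e)Pu
\end{equation}
then gives
\begin{equation}\label{angle}
|u-e|\le Cb/\rho .
\end{equation}
The minimizer is nondegenerate and unique up to sign, so $\Phi^*$ is $C^2$ near $\bc$. Minus its Hessian at $\bc$ is the nonnegative quadratic form
\[
\cQ=-\Phi_{\bc\bc}+\mathcal J,\qquad 0\le\mathcal J(\dot\bc)=\Phi_{ee}^{-1}(\Phi_{e\bc}\dot\bc)\le CV^{-1}|\Phi_{e\bc}\dot\bc|^2 .
\]

\medskip\noindent\emph{Step 2: a formula for $\cQ$.}
Fix the numbers
\[
N=2\zeta_0\Omega'(V_e)\in[c_0,C],\qquad\kappa=-\zeta_0\Omega''(V_e)\in[c\epsilon/V,C\epsilon/V],
\]
and put
\[
\tilde w(x)=w(x)+w_0\chi(x,e)-\tfrac N2(x\cdot e)^2,\qquad X=D^2\tilde w .
\]
With primes referring to a nearby chord,
\[
\Phi(\bc',e)=\cD'\tilde w+\Big[\tfrac N2V_e'-\zeta(x_0')\Omega(V_e')+(w(x_0')-w_0)\cD'\chi\Big].
\]
At $\bc$ the bracket has differential $q\cdot dx_0$, where $q=-\Omega D\zeta_0+(\cD\chi)Dw_0=O(V)$. The first order conditions in $x_1$ and $x_2$ therefore read $D\tilde w_1=D\tilde w_2=D\tilde w_0-q$. In particular,
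\begin{equation}\label{first}
|Dw_1-Dw_2|\ge\tfrac12c_0r,\qquad|\cD[Dw]|\le C(V+br).
\end{equation}
Now differentiate twice along a straight line with direction $\dot\bc=(\xi_1,\xi_2,\dot t)$. The terms containing $\ddot x_0=2\dot t(\xi_1-\xi_2)$ cancel by the first order conditions. This leaves
\begin{equation}\label{Q}
\cQ(\dot\bc)=X_0(\dot x_0)-\sum t_iX_i(\xi_i)-\kappa\dot V_e^2+\mathcal R(\dot\bc)+\mathcal J(\dot\bc),
\end{equation}
where
\[
\mathcal R=2\Omega'\dot V_e\,D\zeta_0\cdot\dot x_0+\Omega\,D^2\zeta(\dot x_0)-(\cD\chi)D^2w_0(\dot x_0)-2(Dw_0\cdot\dot x_0)(\cD\chi)^{\boldsymbol\cdot}.
\]

We use three variations. The first translates the chord, the second slides $x_0$ along it, and the third lengthens it. For $|\eta|=1$,
\[
\begin{array}{l|l|l}
\dot\bc&\dot x_0&\dot V_e\\ \hline
\dot\bc_\eta=(E_1\eta,E_2\eta,0)&E_0\eta+O(\rho^2V)&O(\rho^2V)\\
\dot\bc_s=(0,0,1/r)&u&O(r)\\
\dot\bc_l=(u,-u,(t_2-t_1)/r)&0&r(u\cdot e)^2
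\end{array}
\]
In each case $(\cD\chi)^{\boldsymbol\cdot}=O(br)$ by \eqref{Ddot}. Also $\dot u=O(\rho^2)$ for $\dot\bc_\eta$, and $\dot u=0$ for the other two. Differentiating the expression for $\Phi_e$ in \eqref{Phie}, and using \eqref{Ddot}, \eqref{chi} and \eqref{angle}, we find
\begin{equation}\label{mixed}
|\Phi_{e\bc}\dot\bc_\eta|\le C\Big(br+\frac{br}\rho|\eta\cdot e|+\rho V\Big),\qquad
|\Phi_{e\bc}\dot\bc_s|+|\Phi_{e\bc}\dot\bc_l|\le C\frac{br}\rho .
\end{equation}

\medskip\noindent\emph{Step 3: a gain in one direction.}
We have $b^2\rho^{-2}=o(\epsilon)$ and $\epsilon r^2/V\ge r^{2\sigma}\gg r$. The inequalities $\cQ(\dot\bc_l)\ge0$ and $\cQ(\dot\bc_s)\ge0$ thus give
\begin{equation}\label{along}
-\sum t_iX_i(u)\ge c\,\epsilon r^2/V,\qquad X_0(u)\ge-o(\epsilon r^2/V).
\end{equation}
Since $X$ is bounded, it follows that
\begin{equation}\label{bal}
r^2\le CV/\epsilon,\qquad X_0(u)\ge-o(1),\qquad\cQ(\dot\bc_s)\le C .
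\end{equation}
Define the symmetric matrix $Z\ge0$ by $Z(\eta)=\cQ(\dot\bc_\eta)$. Taking $\eta=E_0^{-1}u$ in \eqref{Q}, we get $Z(\eta)\ge X_0(u)-\sum t_iX_i(u)-Cr$. By \eqref{along},
\begin{equation}\label{gain}
\tr Z\ge c\epsilon .
\end{equation}
On the other hand, \eqref{Q}, \eqref{mixed} and \eqref{bal} give
\begin{equation}\label{Zup}
Z\le-\cD[EXE]+(2C_1K^{-2}+o(1))VI+C\mathcal E,
\end{equation}
where
\[
\mathcal E=\Big(br+\frac{b^2}\epsilon\Big)I+\frac{b^2}{\rho^2\epsilon}\,e\otimes e .
\]

\medskip\noindent\emph{Step 4: use of the equation.}
Consider the function $(x,w,p)\mapsto|E(x)p|^2/(2w)$ on the range allowed by \eqref{rw}. Its gradient tends uniformly to zero, and its Hessian tends uniformly to that of $|p|^2/2$. Moreover $\sum t_i|Dw_i-Dw_0|^2\ge t_1t_2|Dw_1-Dw_2|^2$. Taylor's formula and \eqref{first} yield
\[
\cD\Big[\frac{|EDw|^2}{2w}\Big]\ge\Big(\frac{c_0^2}8-o(1)\Big)V-Cbr .
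\]
By \eqref{prod}, \eqref{first} and the bounds on $g$,
\[
\cD[w\sS-\mathsf C^l\partial_lw]=w_0\cD\sS+o(V)+O\big(br+\rho^{2+\alpha}V^{(1+\alpha)/2}\big).
\]
Also $\cD[Ee\otimes Ee]=o(V)$. Write $\sA=\sA[w]$ and $\mathsf G=\cD[\sS-ED_x^2\chi E]$. Combining these estimates with \eqref{defA}, \eqref{Zup} and \eqref{K}, we obtain
\begin{equation}\label{matrix}
-\cD\sA\ge Z+cVI-w_0\mathsf G-C\mathcal E-C\rho^{2+\alpha}V^{(1+\alpha)/2}I .
\end{equation}

Let $F=D(f_\tau^k)(\sA_0)$, let $m$ be its least eigenvalue, and put $\Theta=F\cdot Z$. By fact (iii), \eqref{req} and \eqref{gain},
\begin{equation}\label{F}
|F|\le C,\qquad m\ge c\rho^{2k},\qquad\Theta\ge c\epsilon m .
\end{equation}
The concavity of $f_\tau$ and the inequality $\sigma<\gamma/2$ give
\[
-F\cdot\cD\sA\le-kf_\tau(\sA_0)^{k-1}\cD[f_\tau(\sA)]\le C\rho^{2k}V^{\gamma/2}=o(\Theta).
\]
Contracting \eqref{matrix} with $F$, we arrive at
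\begin{equation}\label{key}
\Theta+V\tr F\le C\Big(|F\cdot\mathsf G|+F\cdot\mathcal E+\rho^{2+\alpha}V^{(1+\alpha)/2}\tr F\Big).
\end{equation}

\subsection{Proof of Theorem \ref{apt}}\label{s34}

Consider first case (I). By \eqref{rw}, $\Phi^*$ is positive on short chords with midpoint $x_0=0$ in a top eigendirection of $D^2w(0)$. So Section \ref{s33} applies. Here $\mathcal E=0$ and $|\mathsf G|\le C\rho^{2+\alpha}V^{\alpha/2}$. From \eqref{F} and \eqref{key},
\begin{equation}\label{window}
V\le C\rho^{\frac{4+2\alpha}{2-\alpha}},\qquad V^{\frac\alpha2-\sigma}\ge c\rho^{2k-2-\alpha}.
\end{equation}
If $k\ge3$, these inequalities contradict \eqref{sigma} as $\rho\to0$.

Now let $k=2$. The second inequality in \eqref{window} gives $V\ge c\rho^{8/\alpha}$. On this same chord, the function $\Phi^*$ of case (II) is at least $c_0\Omega(V)-CbV\ge c\rho^{8/\alpha}$. Since $\Phi^*\le CV$ on every chord, a maximizing chord for case (II) also has $V\ge c\rho^{8/\alpha}$. By \eqref{sigma} it satisfies \eqref{H}. From now on we work at that chord.

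Let $\mathsf B=\sA_0+\tau(\tr\sA_0)I\in\Gamma_2$. Denote its eigenvalues by $\lambda_1\ge\dots\ge\lambda_n$, its trace by $\Lambda$, and a unit eigenvector for $\lambda_1$ by $\nu$. We have
\begin{equation}\label{X0}
X_0=\sA_0+\frac{|Dw_0|^2}{2w_0}I-Ne\otimes e+O(\rho^2).
\end{equation}
Together with \eqref{bal} and fact (ii), this gives $c\le\Lambda\le C$. Moreover,
\[
F=\Lambda I-\mathsf B+(n-1)\tau\Lambda I,\qquad m=\Lambda-\lambda_1+(n-1)\tau\Lambda .
\]
Thus $\tr F\ge c$, $\tau\le Cm$, and $\sum_{i\ge2}\lambda_i^2\le\Lambda^2-\lambda_1^2\le Cm$. Consequently
\begin{equation}\label{rank1}
\sA_0=\Lambda\,\nu\otimes\nu+O(\sqrt m),\qquad F=\Lambda(I-\nu\otimes\nu)+O(\sqrt m).
\end{equation}
Since $\lambda_2\le\Lambda/\sqrt2$, we also have $F\ge c(I-\nu\otimes\nu)$. Hence $Z(\eta)\le C\Theta$ for unit vectors $\eta\perp\nu$.

Define $\omega>0$ by $\epsilon\omega^2=\Theta+V$. By \eqref{bal} and \eqref{F},
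\begin{equation}\label{omega}
\sqrt\Theta+\sqrt m+r+\rho^2\le C\omega .
\end{equation}
We claim that $|e\cdot\eta|\le C\omega$ for unit vectors $\eta\perp\nu$. Polarizing \eqref{Q} and using \eqref{mixed}, \eqref{bal} and \eqref{H}, we get
\[
\cQ(\dot\bc_\eta,\dot\bc_s)=X_0u\cdot\eta+O(\rho^2+r).
\]
By \eqref{rw} and \eqref{angle}, $|Dw_0|^2|u-e|\le Cb$. So \eqref{X0} gives
\[
X_0u=\sA_0u-N'e+O(\rho^2)\qquad\text{for some }N'\ge c_0/2 .
\]
Since $\cQ\ge0$, the Cauchy--Schwarz inequality gives $\cQ(\dot\bc_\eta,\dot\bc_s)^2\le Z(\eta)\cQ(\dot\bc_s)\le C\Theta$. The claim now follows from \eqref{rank1} and \eqref{omega}.

By the claim, $F=\Lambda P+O(\omega)$ and $F(e)\le C\omega^2$. We have $|\mathsf G|\le Cb$. By \eqref{trace} and \eqref{rsmall}, $|P\cdot\mathsf G|\le C\rho^{4+\alpha/2}$. Therefore \eqref{key} becomes
\[
\epsilon\omega^2\le C\Big(\rho^{4+\alpha/2}+b\omega+\frac{b^2}\epsilon+\frac{b^2\omega^2}{\rho^2\epsilon}\Big).
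\]
Dividing by $\omega^2\ge c\rho^4$, we find $\epsilon\le C(\rho^{\alpha/2}+\rho^{3\alpha/2}/\epsilon)$. This contradicts \eqref{H}, and proves \eqref{goal} for every $k$.

We return to the original scale. By \eqref{goal}, on $B_{2/3}$ the matrix $\sA+\tau(\tr\sA)I$ stays in a fixed compact subset of $\Gamma_k$. There the equation is concave and uniformly elliptic, with H\"older coefficients. The Evans--Krylov and Caffarelli estimates \cite[Chapters 6 and 8]{CC} give an interior $C^{2+\gamma'}$ bound for some $\gamma'>0$. Linearizing $f_\tau$ at a point $x'$ then leaves an error $O(|x-x'|^{2\gamma'})$. The pointwise Schauder estimate for constant coefficients therefore improves $\gamma'$ to $\min(2\gamma',\gamma)$. Finitely many repetitions complete the proof. \hfill$\Box$

\subsection{Counterexamples at the threshold}

\begin{proof}[Proof of Theorem \ref{sharp}]
Let $s=|y|$, $\varsigma=s^{1+\beta}$, $w=1+\varsigma$ and $l=n-k+1$. We look for
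\[
g=|dy|^2+h(s)^2|dz|^2,\qquad h(0)=1,\qquad\theta:=h'/h=s^{1+2\beta}q,
\]
with $q$ an analytic function of $\varsigma$. Primes denote $d/ds$. Put
\[
H=\theta'+(k-2)\theta/s=s^{2\beta}\big(sq'+(k-1+2\beta)q\big).
\]
The Ricci eigenvalues of $g$ in the radial, angular and $z$ directions are $-l(\theta'+\theta^2)$, $-l\theta/s$ and $-H-l\theta^2$. So the Schouten eigenvalue in the $z$ directions is
\[
-\frac{k-2}{(n-1)(n-2)}H+\mathrm{const}\cdot\theta^2 .
\]
The eigenvalues of $\nabla_g^2w$ are $w''$, $w'/s$ and $\theta w'$. Hence those of $\sA[w]$ are
\[
s^{\beta-1}a_1,\qquad s^{\beta-1}a_2,\qquad s^{\beta-1}\varsigma a_3,
\]
with multiplicities $1$, $k-2$ and $l$. The $a_i$ are analytic in $(\varsigma,q,sq')$. At $\varsigma=0$ they equal
\[
a_1=\beta(1+\beta),\quad a_2=1+\beta,\quad
a_3=-\frac{(1+\beta)^2}2-\frac{(k-2)\big(sq'+(k-1+2\beta)q\big)}{(n-1)(n-2)} .
\]
Our choice of $\beta$ gives $s^{k(\beta-1)}\varsigma=1$. The equation $w^k\sigma_k(\sA[w])=1$ is therefore
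\[
l\,a_1a_2^{k-2}a_3+\varsigma\,G_1(\varsigma,q,sq')=1,
\]
with $G_1$ analytic. Because $k\ge3$, there is $q_0$ such that $(\varsigma,q,sq')=(0,q_0,0)$ solves it, and near this point we can solve for $sq'$. The result is
\[
(1+\beta)\varsigma\frac{dq}{d\varsigma}=-(k-1+2\beta)(q-q_0)+\varsigma\,G_2(\varsigma,q),
\]
with $G_2$ analytic. This is a Briot--Bouquet equation whose exponent $-(k-1+2\beta)/(1+\beta)$ is not a positive integer. It thus has an analytic solution with $q(0)=q_0$ \cite[Chapter 11]{Hi}.

Then $\log h$ is $\varsigma^2=|y|^{2+\alpha_k}$ times an analytic function of $\varsigma$, so $g\in C^{2+\alpha_k}$. For small $s>0$ all the $a_i$ are positive, so $w$ solves \eqref{eq} classically there. The radial Schouten eigenvalue of $w^{-2}g$ is comparable to $s^{\beta-1}$, and hence is unbounded.

It remains to check the points with $y=0$. No $C^2$ function touches $w$ from above there. If $\varphi$ touches from below, then $D\varphi=0$ and $D_z^2\varphi\le0$ at the contact point. Since $g-I$ vanishes there together with its first two derivatives, $\sA[\varphi]=D^2\varphi$. This matrix has at most $k-1$ positive eigenvalues, so it is not in $\Gamma_k$.
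\end{proof}

\section{The Dirichlet problem in small balls}\label{s4}

Let $g$, $\psi$ and $w$ be as in Theorem \ref{main}, with $\gamma<1$. For a symmetric matrix $M$ and $s>0$, let $G_\tau(M,s)$ be the unique $t\in\RR$ such that $M-tI\in\Gamma^\tau$ and $f_\tau(M-tI)=s$. The function $G_\tau$ is smooth, concave and homogeneous of degree one. It satisfies
\[
\tr D_MG_\tau=1,\qquad D_MG_\tau\ge\frac\tau{1+n\tau}I,\qquad-1\le\partial_sG_\tau<0,\qquad G_\tau\ge G_0 .
\]
Equation \eqref{eqt} is equivalent to $\cG_\tau[w]=0$, where
\[
\cG_\tau[v]=G_\tau(\sA[v],\psi/v).
\]
For $\tau=0$ the viscosity formulations are equivalent as well. Since $|p|^2/v$ and $1/v$ are convex, $\cG_\tau$ is concave in $(v,Dv,D^2v)$.

Fix a point, and choose coordinates centred there with $g(0)=I$. Put
\[
\phi=\tfrac14w(0)+2L|x|^2,\qquad\bar\phi=\tfrac12w(0)+L|x|^2 .
\]
At the origin $\cG_\tau[\phi]=4L+O(1)$ and $\cG_\tau[\bar\phi]=2L+O(1)$, uniformly in $\tau$ and $L$. We can therefore fix a large $L$, and then a small ball $B$ about the origin, such that
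\begin{equation}\label{barriers}
\phi<\bar\phi<w,\qquad\cG_\tau[\phi]>\cG_\tau[\bar\phi]>0\quad\text{on }\bar B,\text{ for all }\tau\in[0,1].
\end{equation}
We also take $B$ so small that $\Delta_g+\tr\sS$ satisfies the maximum principle in $B$. Taking the trace of \eqref{defA} shows that, for $v\in C^2$,
\begin{equation}\label{subh}
\cG_\tau[v]\ge0\quad\Longrightarrow\quad(\Delta_g+\tr\sS)v\ge0 .
\end{equation}

\begin{lem}\label{comp}
Let $\underline v,\overline v\in C(\bar B)$ be a positive viscosity subsolution and a positive viscosity supersolution of $\cG_\tau=0$, one of which is in $C^2(B)$. If $\overline v>\phi$ on $\bar B$ and $\underline v\le\overline v$ on $\partial B$, then $\underline v\le\overline v$ in $B$.
\end{lem}

\begin{proof}
Otherwise $(1-s)\underline v+s\phi$ touches $\overline v$ from below for some $s\in(0,1)$, necessarily at an interior point. If $\underline v\in C^2$, then $\cG_\tau$ is positive on this function by concavity, which is a contradiction. If $\overline v\in C^2$, then $(\overline v-s\phi)/(1-s)$ touches $\underline v$ from above. Concavity now gives $\cG_\tau[\overline v]>0$ at the contact point, again a contradiction.
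\end{proof}

\begin{lem}\label{dir}
Let $0<\tau\le1$, and let $\varphi\in C^\infty(\partial B)$ satisfy $\varphi\ge w$. There is $v\in C^2(\bar B)$ with $v>\phi$, $\cG_\tau[v]=0$ in $B$, and $v=\varphi$ on $\partial B$.
\end{lem}

\begin{proof}
We apply the continuity method, among functions $v\in C^{2+\delta}(\bar B)$ with $v>\phi$ on $\bar B$, to
\[
\cG_\tau[v]=(1-s)\cG_\tau[\bar\phi]\ \text{ in }B,\qquad v=(1-s)\bar\phi+s\varphi\ \text{ on }\partial B .
\]
Here $\delta>0$ is small. Both $\delta$ and the constants in this proof may depend on $\tau$. For $s=0$ we take $v=\bar\phi$.

Let $\mathcal L$ be the linearization at a solution. Concavity and \eqref{barriers} give $\mathcal L(v-\phi)\le\cG_\tau[v]-\cG_\tau[\phi]<0$. So $\mathcal L$ has a positive strict supersolution and is invertible. This proves openness.

For closedness, note first that $\phi<v\le C$ by \eqref{subh}. By the homogeneity of $G_\tau$, we have $|a\cdot D^2v|\le C(1+|Dv|^2)$ for a uniformly elliptic matrix field $a$. The Krylov--Safonov estimate for bounded solutions of such inequalities \cite{Tr} bounds $v$ in $C^{\theta}(\bar B)$ for some $\theta>0$.

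Writing $G_\tau$ as the infimum of its tangent planes turns the equation into
\[
\inf_\iota\big(a_\iota(x)\cdot D^2v+f_\iota(x)\big)=0,
\]
with $a_\iota$ uniformly elliptic and bounded in $C^\delta$. For such equations and small $\delta$, Safonov's global estimate \cite{Sa} bounds $\|v\|_{C^{2+\delta}(\bar B)}$ by a constant times $\sup_\iota\|f_\iota\|_{C^\delta}+\|v\|_{C^{2+\delta}(\partial B)}$. Interpolating with the $C^\theta$ bound, we get
\[
\|v\|_{C^{2+\delta}}\le C(1+\|Dv\|_{L^\infty})(1+\|Dv\|_{C^\delta})\le C\big(1+\|v\|_{C^{2+\delta}}\big)^{\frac{2+\delta-2\theta}{2+\delta-\theta}}.
\]
Thus the solutions are bounded in $C^{2+\delta}(\bar B)$. A limit $v$ of solutions satisfies $v\ge\phi$, strictly on $\partial B$. It cannot touch $\phi$ in $B$, since $\cG_\tau[v]<\cG_\tau[\phi]$. This proves closedness.
\end{proof}

\section{Regularity of viscosity solutions}\label{s5}

\begin{proof}[Proof of Theorem \ref{main}]
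Assume first that $\gamma<1$, and let $B$ be the ball of Section \ref{s4}. Choose smooth functions $\varphi_j\ge w$ on $\partial B$ that converge uniformly to $w$. Let $v_j$ be given by Lemma \ref{dir} with $\tau=1/j$ and $\varphi=\varphi_j$. Let $h_j$ and $h$ solve $(\Delta_g+\tr\sS)h=0$ with boundary values $\varphi_j$ and $w$ respectively.

Since $G_\tau\ge G_0$, the function $w$ is a viscosity subsolution of $\cG_{1/j}=0$. Lemma \ref{comp} and \eqref{subh} give
\[
w\le v_j\le h_j\quad\text{in }B .
\]
By Theorem \ref{apt}, the $v_j$ are bounded in $C^{2+\gamma}_{loc}(B)$. A subsequence converges in $C^2_{loc}$ to a solution $v\in C^{2+\gamma}_{loc}(B)$ of $\cG_0[v]=0$ with $w\le v\le h$. In particular $v$ is continuous on $\bar B$ and equals $w$ on $\partial B$. Since $w$ is also a viscosity supersolution, Lemma \ref{comp} gives $v\le w$. Hence $w=v\in C^{2+\gamma}_{loc}(B)$.

If $1<\gamma\le\alpha$, or if the data are smooth, the case just proved shows that $w$ is a classical solution with H\"older continuous second derivatives. The remaining regularity follows from difference quotients and linear Schauder theory.
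\end{proof}

\begin{rem}
Results for smooth solutions of \eqref{eq} now apply to continuous viscosity solutions. For example, by the Liouville theorem of Li and Li \cite{LL03,LL05}, every entire continuous viscosity solution on Euclidean $\RR^n$ with constant $\psi$ defines a round metric.
\end{rem}

\end{document}
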